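\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\PP{\mathrm{P}}
\def\d{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\mS{\mathcal{S}}
\def\mH{\mathcal{H}}
\def\mQ{\mathcal{Q}}
\def\mE{\mathcal{E}}
\def\mV{\mathcal{V}}
\def\mG{\mathcal{G}}
\def\fG{\mathfrak{G}}
\def\cell{\mathsf{c}}
\def\osc{\operatorname{osc}}
\def\arccosh{\operatorname{arccosh}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{\bfseries Gaussian fluctuations of the $\beta$-Plancherel measure \\ and of its shifted version}
\author{Claude}
\date{Autonomous unpublished manuscript}

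\begin{document}
\maketitle

\begin{abstract}
The $\beta$-Plancherel measure gives a partition $\lambda$ of $n$ a probability proportional to $(\dim\lambda)^\beta$. Its shifted version is defined in the same way on strict partitions. For general $\beta$ these measures are log-gases on the integer lattice with no known integrable structure. We prove that Kerov's central limit theorem holds for both of them, for every $\beta>0$, with the covariance at $\beta=2$ multiplied by exactly $2/\beta$. The proof rests on an approximate symmetry: inserting a lattice segment into the boundary of the diagram, where the limit shape has the same slope, is equivalent to an exponential tilt of the measure. The Farey structure of the rational slopes then forces the limit to be Gaussian.

\smallskip\noindent
{\bfseries 2020 Mathematics Subject Classification} : Primary 60C05; Secondary 05E10, 60F05, 82B20.

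\noindent
{\bfseries Key Words and Phrases} : Plancherel measure, strict partitions, Kerov's central limit theorem, lattice log-gas, Farey fractions, depoissonization.
\end{abstract}

\section{Introduction}

Let $\dim\lambda$ be the number of standard tableaux of shape $\lambda$. Under the Plancherel measure $(\dim\lambda)^2/n!$, the Young diagram of $\lambda\vdash n$, rescaled by $\sqrt n$, has a limit shape \cite{LS,VK}. Kerov \cite{Kerov} (see \cite{IO}) found the fluctuations around this shape. The number of boxes on the diagonal of content $2\sqrt n\cos\phi$, centered and not rescaled, converges as a generalized function of $\phi$ to
\begin{equation}\label{Kerov}
\frac1\pi\sum_{j\ge2}\xi_j\frac{\sin j\phi}{\sqrt j},
\end{equation}
where the $\xi_j$ are independent standard Gaussian variables.

Projective representations give a shifted version of the Plancherel measure on strict partitions. Matsumoto \cite{Matsumoto} showed that the correlation functions of its poissonization are pfaffians, and deduced that the first rows obey the same limit law as in the unshifted case \cite{BDJ,BOO}. The analogue of \eqref{Kerov} is due to Ivanov \cite{Ivanov}. All these results use identities that are special to the exponent $2$, and one would like to know which conclusions survive without them.

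The natural test case is the $\beta$-Plancherel measure of Baik and Rains \cite{BR}, which is proportional to $(\dim\lambda)^\beta$. Its limit shape does not depend on $\beta$ (see e.g.\ \cite{HX}). For $\beta=1$ the fluctuations were found by M\'eliot \cite{Meliot}, using the Gelfand model. To our knowledge they have not been determined for any other $\beta\neq 2$. The existing central limit theorems with a general parameter $\beta$ concern different measures, namely the Jack deformation \cite{DF} and the discrete $\beta$-ensembles \cite{BGG,BoGG}. In those, the interaction $|x-y|^\beta$ is replaced by a ratio of Gamma functions, for which exact identities such as Nekrasov's equations hold. No such identities are known for $|x-y|^\beta$ itself; see \cite[Section 1.2]{BGG}.

There is also a reason to doubt that the answer is the same for all $\beta$. A log-gas on a lattice is expected to crystallize at rational densities when $\beta$ is large \cite{NS}. The closely related discrete Gaussian chain with $1/r^2$ interaction is localized at low temperature \cite{FZ}, and its Gaussian limit is proved at high temperature \cite{Garban}. The limit shape passes through every rational density.

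We prove that, in spite of this, the fluctuations of the $\beta$-Plancherel measure are given by $\sqrt{2/\beta}$ times \eqref{Kerov} for every $\beta>0$, and that the corresponding statement holds for strict partitions (see Theorem \ref{main}).

Our proof makes use of the rational densities. Encode the boundary of $\lambda$ as a sequence of zeros and ones. Near the point where the density of ones is $l/k$, we insert a word of length $k$ containing $l$ ones. This word carries no net charge, so its cost splits into a local term and a linear statistic of the diagram. Averaging over the place of insertion removes the local term. As a result, the Laplace transform of the fluctuations, divided by its expected Gaussian value, is asymptotically periodic with respect to a lattice of piecewise linear functions (see Theorem \ref{insertion}). This lattice has a basis indexed by the Farey fractions, whose elements are so short that a periodic Laplace transform must be trivial. In the final section we pass from the poissonized measure to fixed $n$ by a local limit theorem.

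Several ingredients are adapted from elsewhere. Averaging over insertions goes back to Widom \cite{Widom}. The basis consists of the Schauder hats of Mundici \cite{Mundici}. The rigidity estimate is in the spirit of Ameur \cite{Ameur}, and the treatment of high frequencies in the last section is in the spirit of Dobrushin and Tirozzi \cite{DT}. Apart from classical facts, the only result we quote is the discrete Pr\'ekopa--Leindler inequality of \cite{KL,HKS}.

\section{$\beta$-Plancherel measures and their limit distributions}

We follow the notation of \cite{Macdonald}. Let $H_\lambda=|\lambda|!/\dim\lambda$ be the product of the hook lengths of $\lambda$, and let $c(\square)=j-i$ be the content of the box $\square=(i,j)$. For a strict partition $\mu$, let $g^\mu$ be the number of standard shifted tableaux of shape $\mu$. Fix $\beta>0$. The {\it $\beta$-Plancherel measure} and its {\it shifted version} are the probability measures proportional to
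$$
(\dim\lambda)^\beta\quad(\lambda\vdash n)\qquad\text{and}\qquad
\bigl(2^{-\ell(\mu)/2}g^\mu\bigr)^\beta\quad(\mu\vdash n\ \text{strict}).
$$
For $\beta=2$ the second is the measure of \cite[Section 4.1]{Matsumoto}.

We treat the two cases together. Identify a strict partition $\mu$ with its {\it double diagram} $\lambda$, which has Frobenius coordinates $(\mu_1,\mu_2,\dots|\,\mu_1-1,\mu_2-1,\dots)$. The product formulas for $\dim\lambda$ and $g^\mu$ give $H_\lambda=2^{\ell(\mu)}(|\mu|!/g^\mu)^2$. In the ordinary case put $\iota=1$ and let $\mS$ be the set of all partitions. In the shifted case put $\iota=2$ and let $\mS$ be the set of all double diagrams. Write
$$
b=\beta/\iota,\qquad S(\lambda)=|\lambda|/\iota .
$$
In both cases our measure is proportional to $H_\lambda^{-b}$ on $\{\lambda\in\mS\mid S(\lambda)=n\}$.

Define a Gaussian generalized function on $[-2,2]$ by
\begin{equation}\label{field}
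\fG(2\cos\phi)=\frac1\pi\sqrt{\frac2b}\,\sum_j\xi_j\frac{\sin j\phi}{\sqrt j},
\end{equation}
where $j$ runs over all positive integers if $\iota=1$, and over the odd ones if $\iota=2$. Let $\fG^0$ be the same series without the term $j=1$. Termwise integration defines $\fG(f)=\int_{-2}^2f\fG\,\d x$, with variance $O(\|f\|_{L^2}^2)$. For $N>0$ put
$$
Y_N(f)=\frac1N\sum_{\square\in\lambda}f\Bigl(\frac{c(\square)}N\Bigr).
$$

\begin{thm}\label{main}
Let $\beta>0$, and let $f:\bR\to\bR$ be locally Lipschitz and of at most polynomial growth. Under the $\beta$-Plancherel measure $(\iota=1)$ and under its shifted version $(\iota=2)$,
$$
Y_{\sqrt{\iota n}}(f)-\bE\,Y_{\sqrt{\iota n}}(f)\longrightarrow\fG^0(f)\qquad(n\to\infty)
$$
in distribution and with all moments.
\end{thm}

Both sides are linear in $f$, so the convergence holds jointly for finitely many test functions. The choice $f(x)=U_{j-1}(x/2)$, where $U_{j-1}(\cos\phi)=\sin j\phi/\sin\phi$, gives the following.

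\begin{cor}
Under the $\beta$-Plancherel measure, the centered sums
$$
n^{-1/2}\sum_{\square\in\lambda}U_{j-1}\bigl(c(\square)/2\sqrt n\bigr),\qquad j=2,3,\dots,
$$
converge to independent Gaussian variables with variances $2/(\beta j)$. In particular, the character ratio on a transposition satisfies $n\chi^\lambda((12))/\dim\lambda\to\mathcal N(0,4/\beta)$.
\end{cor}

The {\it poissonization} with parameter $N>0$ is the probability measure
\begin{equation}
\PP_N(\lambda)\propto\bigl(N^{|\lambda|}/H_\lambda\bigr)^b,\qquad\lambda\in\mS .
\end{equation}
Conditioning it on $S=n$ gives back the measure above. For $\beta=2$ the variable $S$ is Poisson with mean $N^2/\iota$.

\begin{thm}\label{poisson}
For $\beta$ and $f$ as in Theorem \ref{main}, under $\PP_N$ we have $Y_N(f)-\bE\,Y_N(f)\to\fG(f)$ as $N\to\infty$, in distribution and with all moments.
\end{thm}

We prove Theorem \ref{poisson} first. The letters $C$ and $c$ denote positive constants that may change from line to line. An event is {\it overwhelmingly likely} if its complement has probability $O(N^{-A})$ for every $A$. Throughout, $N$ is large and
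$$
M=(\log N)^4 .
$$

\section{The lattice log-gas}

\subsection{The energy}

Put $\eta_u=1$ if $u\in\{\lambda_i-i\mid i\ge1\}$, and $\eta_u=0$ for the other $u\in\bZ$. We call $u$ a {\it particle} or a {\it hole} accordingly. The height function is $h(u)=\sum_{v\ge u}\eta_v$, and $h(u)-\max(-u,0)$ is the number of boxes of content $u$. Double diagrams are characterized by
\begin{equation}\label{mirror}
\eta_0=0,\quad \eta_u+\eta_{-u}=1\quad(u\ge1),
\end{equation}
or equivalently by $h(1-u)=h(u)+u-1$ for $u\ge1$.

A real sequence $\varrho$ is {\it frozen} if $\varrho_u=1$ for $u\ll0$ and $\varrho_u=0$ for $u\gg0$. Every frozen sequence of zeros and ones is a translate of the sequence of a unique partition. Put $\kappa(z)=\log(\max(|z|,1/4)/N)$ for $z\in\bC$, and
$$
\mH(\varrho)=\sum_{u<v}(1-\varrho_u)\varrho_v\,\kappa(v-u)+\frac12\sum_u(1-\varrho_u)\varrho_u\,\kappa(0).
$$
This is invariant under translations. The boxes of $\lambda$ correspond to the pairs (hole $u$, particle $v$) with $u<v$, and the hook length is $v-u$. Hence $\PP_N(\lambda)\propto e^{-b\mH(\eta)}$.

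For $d\ge1$ let $J(d)=2\kappa(d)-\kappa(d+1)-\kappa(d-1)$. Thus $J(1)=\log2$, and $J(d)=-\log(1-d^{-2})$ for $d\geq2$. The function $J$ is decreasing, $J(d)\asymp d^{-2}$, and $J(d)-J(d+1)=O(d^{-3})$. Put
$$
\mQ(G)=\sum_{u<v}J(v-u)\bigl(G(u)-G(v)\bigr)^2 .
$$
For an interval of sites $I=[a,a+L)$, let $\mQ_I$ be the same sum over $a\le u<v\le a+L$. If $L\le N$ and $G$ has oscillation $O(M)$, the pairs with exactly one point in $[a,a+L]$ contribute $O(M^2\log N)$ to $\mQ(G)$. We use this {\it cutting bound} repeatedly.

\begin{lem}\label{quadratic}
Let $\varrho$ be frozen and let $e$ be finitely supported. Then
\begin{gather}
\mH(\varrho+e)=\mH(\varrho)+\sum_ue_u\Pi_\varrho(u)-\frac12\sum_{u,v}e_ue_v\kappa(u-v),\label{exp1}\\
\Pi_\varrho(u)=\sum_{v<u}(1-\varrho_v)\kappa(u-v)-\sum_{v>u}\varrho_v\kappa(v-u)+\bigl(\tfrac12-\varrho_u\bigr)\kappa(0).\notag
\end{gather}
If $\sum e_u=0$ and $G(u)=\sum_{v\ge u}e_v$, then
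\begin{equation}\label{exp2}
\mH(\varrho+e)=\mH(\varrho)+\sum_uF_\varrho(u)G(u)+\frac12\mQ(G),\qquad
F_\varrho(u)=\sum_w(\varrho_{w-1}-\varrho_w)\kappa(u-w).
\end{equation}
\end{lem}

\begin{proof}
Formula \eqref{exp1} is the expansion of a quadratic polynomial. Summation by parts gives \eqref{exp2} with $F_\varrho(u)=\Pi_\varrho(u)-\Pi_\varrho(u-1)$. The function $\Pi_\varrho$ is affine in $\varrho$, and $\varrho$ is the affine combination of the steps $\mathbf 1_{u<w}$ with coefficients $\varrho_{w-1}-\varrho_w$. For the step $\mathbf 1_{u<0}$ we have
\begin{equation}\label{step}
\Pi(u)=-\Pi(-1-u)=\tfrac12\kappa(0)+\kappa(1)+\dots+\kappa(u)\qquad(u\ge0),
\end{equation}
so that $\Pi(u)-\Pi(u-1)=\kappa(u)$ for all $u$.
\end{proof}

Let $\sigma(x)=\pi^{-1}\arccos(x/2)$ on $[-2,2]$, extended by $1$ on the left and by $0$ on the right. The measure $\vartheta=-\d\sigma$ is the arcsine law. Its potential $\int\log|x-w|\,\vartheta(\d w)$ equals $0$ for $|x|\le2$ and $\arccosh(|x|/2)$ otherwise. We expand $\mH$ around the sequence
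$$
s_u=\sigma\bigl((u+\tfrac12)/N\bigr).
$$
Since $s_u+s_{-1-u}=1$, the sequence $\eta-s$ has sum zero. From now on
$$
G(u)=G_\lambda(u)=\sum_{v\ge u}(\eta_v-s_v)
$$
denotes the deviation of $h$ from the limit shape. For a double diagram, $G(1-u)=G(u)-s_{u-1}$ for $u\geq1$.

By Stirling's formula, $\Pi(u)$ in \eqref{step} equals $u(\log(|u|/N)-1)+O(\log N)$ for $|u|\le 2N^3$. Averaging over the position of the step, we get
\begin{equation}\label{Pis}
\Pi_s(u)=N\operatorname{sgn}(u)\int_2^{\max(2,|u|/N)}\arccosh(x/2)\,\d x+O(\log N)\qquad(|u|\le N^3).
\end{equation}
Comparing the sum in \eqref{exp2} with the potential of $\vartheta$, we also get
\begin{equation}\label{Fs}
F_s(u)=O(N^{-1}\log N)\qquad\text{for $u/N$ in a compact subset of $(-2,2)$.}
\end{equation}

\subsection{Rigidity}

We call $\lambda$ {\it rigid} if $|G|\le M$ everywhere and $G(u)=0$ for $|u|\ge2N+2\sqrt N$.

\begin{prop}\label{rigidity}
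Under $\PP_N$ it is overwhelmingly likely that $\lambda$ is rigid.
\end{prop}

\begin{proof}
The empty partition has weight $1$, and $H_\lambda\ge\sqrt{|\lambda|!}$. Hence
\begin{equation}\label{tail}
\PP_N(|\lambda|=j)\le2^j(eN^2/j)^{bj/2},
\end{equation}
and we may assume that $e=\eta-s$ is supported in $[-N^3,N^3]$. All sites below lie in this interval.

Let $\iota=1$. By \eqref{exp1}, moving a particle from $v$ to a hole $u$ changes $\mH$ by $\Pi_\eta(u)-\Pi_\eta(v)+O(\log N)$. This move is injective, so
$$
\bE\bigl[\mathbf 1_{\eta_u=0,\,\eta_v=1}\,e^{b(\Pi_\eta(v)-\Pi_\eta(u))}\bigr]\le N^C .
$$
By Markov's inequality and a union bound, it is overwhelmingly likely that there is a number $\omega$ with
\begin{equation}\label{chem}
\Pi_\eta\ge\omega-\log^2N\ \text{ at all holes},\qquad\Pi_\eta\le\omega+\log^2N\ \text{ at all particles}.
\end{equation}
For $\iota=2$ we use only the moves with $v=-u$, which preserve \eqref{mirror}. The sequence $(1-\eta_{-u})$ differs from $\eta$ only at $0$, so $\Pi_\eta(-u)=-\Pi_\eta(u)+O(\log N)$. This gives \eqref{chem} with $\omega=0$.

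Put $V(z)=-\sum_ve_v\kappa(z-v)$, so that $\Pi_\eta=\Pi_s+V$ on $\bZ$. The function $V$ is continuous on the Riemann sphere, and $V(\infty)=0$. It is subharmonic off the circles $|z-v|=1/4$ with $e_v>0$. Such a $v$ is a particle with $v>-2N-1$. Hence $V(v)\le\omega+C\log^2N$ by \eqref{Pis} and \eqref{chem}, and $V(z)=V(v)+O(\log N)$ on the circle. The maximum principle gives $V\le\omega+C\log^2N$ everywhere. In the same way $V\ge\omega-C\log^2N$. Evaluating at $\infty$, we find that $\omega$ and $V$ are $O(\log^2N)$.

Now $\Pi_s\le C\log^2N$ at particles and $\Pi_s\ge-C\log^2N$ at holes. By \eqref{Pis}, $e$ is supported in $|u|\le2N+\sqrt N$.

Finally let $W(z)=\sum_ve_v\log(z-v)$ on the upper half-plane. Its real part is $-V$ for $\operatorname{Im}z\ge1/4$, so $|W'(z)|\le C\log^2N/\operatorname{Im}z$ for $\operatorname{Im}z\ge1$. Since $W(u+\ii N^2)=O(1)$, we get $W(u+\ii)=O(\log^3N)$. This proves $|G|\le M$, because $\operatorname{Im}W(u+\ii)=\pi G(u)+O(\log N)$.
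\end{proof}

Define the local energy at $y\in\bZ$ by
$$
\mE(y)=\sum_{u\ne y}\frac{(G(u)-G(y))^2}{(u-y)^2}.
$$

\begin{lem}\label{local}
Let $I$ be an interval of sites with $M^3\le|I|\le\sqrt N$, such that $I/N$ lies in a fixed compact subset of $(-2,2)$. If $\iota=2$, assume that $I\subset[1,\infty)$.

{\rm(a)} Let $\tilde\lambda\in\mS$ be obtained from $\lambda\in\mS$ by permuting the letters in $I$ (and correspondingly in $-I$ if $\iota=2$). If $|G_\lambda|,|G_{\tilde\lambda}|\le10M$, then
$$
\log\frac{\PP_N(\lambda)}{\PP_N(\tilde\lambda)}=-\frac\beta2\bigl(\mQ_I(G_\lambda)-\mQ_I(G_{\tilde\lambda})\bigr)+O(M^2\log N).
$$

{\rm(b)} It is overwhelmingly likely that $\sum_{y\in I}\mE(y)\le C|I|$.
\end{lem}

\begin{proof}
Part (a) follows from \eqref{exp2}, \eqref{Fs} and the cutting bound. For $\iota=2$ the interval $-I$ contributes $\mQ_I+O(M)$ to $\mQ$, and $2b=\beta$.

For (b), let $\lambda$ be rigid. Choose $\tilde\lambda$ so that its height on $I$ is the integer part of the linear interpolation between the boundary values. Then $\mQ_I(G_{\tilde\lambda})\le C|I|$. By (a),
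$$
\PP_N\bigl(\text{$\lambda$ is rigid and }\mQ_I(G)>C_1|I|\bigr)\le2^{|I|}e^{-\beta(C_1-C)|I|/2+O(M^2\log N)}\le e^{-M^3}
$$
for a large constant $C_1$. For rigid $\lambda$ we have $\sum_{y\in I}\mE(y)\le C\mQ_I(G)+O(M^2\log N)$.
\end{proof}

\subsection{Exponential moments}

Let $\PP^*$ be $\PP_N$ conditioned on the event that $G(u)=0$ for $|u|\ge3N$, and let $\bE^*$ be its expectation. Test functions now belong to $L^2(-4,4)$, with norm $\|f\|$ and bilinear pairing $\langle f,\psi\rangle=\int f\psi\,\d x$. Put
$$
\langle f,G\rangle=\int f(x)\,G(\lfloor Nx\rfloor)\,\d x,\qquad
X_N(f)=\langle f,G\rangle-\bE^*\langle f,G\rangle,\qquad
\Phi_N(f)=\bE^*e^{X_N(f)} .
$$

\begin{prop}\label{moments}
For real $f$ we have $0\le\log\Phi_N(f)\le C(\|f\|+\|f\|^2)$. In particular, $\bE^*X_N(f)^2\le C\|f\|^2$.
\end{prop}

\begin{proof}
We use the following inequality \cite{KL,HKS}. If $F_1,\dots,F_4:\bZ^d\to[0,\infty)$ satisfy
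$$
F_1(x)F_2(y)\le F_3\bigl(\lfloor\tfrac{x+y}2\rfloor\bigr)F_4\bigl(\lceil\tfrac{x+y}2\rceil\bigr)\qquad(x,y\in\bZ^d),
$$
with coordinatewise rounding, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$.

Take as coordinates the heights $h(u)$ with $|u|<3N$, keeping only $u\ge1$ if $\iota=2$. If $h$ and $h'$ lie in the support of $\PP^*$, so do both roundings of $(h+h')/2$. Let $\Delta=h-h'$, and let $\bar\Delta\in\{0,1\}$ be its parity. By \eqref{exp2}, replacing $h,h'$ by the two roundings lowers their total energy by
$$
K=\tfrac14\bigl(\mQ(\Delta)-\mQ(\bar\Delta)\bigr)\ge\frac14\sum_{u<v}J(v-u)\bigl((\Delta(u)-\Delta(v))^2-1\bigr)_+ .
$$
Keeping only the terms with $3N\le v\le4N$, we get $N^{-1}\sum_u\Delta(u)^2\le C(1+K)$. Hence $\langle f,\Delta\rangle-bK\le C(\|f\|+\|f\|^2)$. Taking $F_1,F_2=\PP^*e^{\pm X_N(f)}$, and for $F_3=F_4$ a multiple of $\PP^*$, we obtain
$$
\Phi_N(f)\Phi_N(-f)\le e^{C(\|f\|+\|f\|^2)} .
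$$
Both factors are at least $1$ by Jensen's inequality. The last assertion follows by applying the bound to $\pm f/\|f\|$.
\end{proof}

\section{Insertion of a lattice segment}

For a fraction $r=l/k\in(0,1)$ in lowest terms, put $x_r=2\cos\pi r$, so that $\sigma(x_r)=r$. Define
$$
\tau_r(t)=\min\{(k-l)t,\;l(1-t)\}\quad(0\le t\le1),\qquad
\gamma_r(x)=k\int\frac{\vartheta(\d w)}{|x-w|},
$$
where the integral is over those $w$ for which $x_r$ lies between $x$ and $w$. The function $\gamma_r$ is monotone on each side of $x_r$ and has a logarithmic singularity at $x_r$.

The $\tau_r$ form a basis of the space of continuous piecewise linear functions on $[0,1]$ that have rational break points and vanish at $0$ and $1$. Let $\Gamma\mapsto f_\Gamma$ be the linear map on this space with $f_{\tau_r}=b\gamma_r$. Our {\it generators} are
$$
\hat\tau_r=\tau_r\quad(\iota=1,\ 0<r<1),\qquad\hat\tau_r=\tau_r+\tau_{1-r}\quad(\iota=2,\ 0<r\le1/2).
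$$
A complex test function $f$, which may depend on $N$, is {\it admissible} if $\|\operatorname{Re}f\|=O((\log N)^{1/4})$ and
$$
\|f\|+\sup_{t\ne0}|t|^{-1/2}\|f(\cdot+t)-f\|_{L^1}=O(M^{10}).
$$
In this section $r$ lies in a fixed compact subset of $(0,1)$, and $k\le(\log N)^{1/4}$. Then $\gamma_r$ is admissible.

\begin{thm}\label{insertion}
Let $\Gamma$ be a sum of a bounded number of terms $\pm\hat\tau_r$, and let $f$ be admissible. Then
\begin{equation}\label{period}
\Phi_N(f+f_\Gamma)=\Phi_N(f_\Gamma)\,e^{\langle f,\Gamma\circ\sigma\rangle}\,\Phi_N(f)+O(N^{-c}).
\end{equation}
\end{thm}

For the proof we fix $r$ and put
$$
R=\lfloor N^{1/5}\rfloor,\qquad D=T=\lfloor N^{1/20}\rfloor,\qquad \cell=1^l0^{k-l}.
$$
We call the word $\cell$ the {\it cell}. For a word $w\in\{0,1\}^L$ and $0\le j\le L$, let $p_w(j)=\sum_{i\le j}(r-w_i)$. Write $\mQ(w)$ and $\osc w$ for the energy $\mQ_{[0,L)}(p_w)$ and the oscillation of $p_w$. Note that $p_\cell(k)=0$. Inserting $\cell$ into a word therefore adds $k$ new values to $p_w$ and does not alter the old ones.

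For $D\le y\le L-D$, the local cost of inserting $\cell$ after the $y$-th letter is
$$
\Delta_y(w)=\mQ(w_{y-D+1}\cdots w_y\,\cell\,w_{y+1}\cdots w_{y+D})-\mQ(w_{y-D+1}\cdots w_{y+D}).
$$
Let $p$ be a function on an interval of $\bZ$, possibly $\bZ$ itself, with oscillation $O(M)$. Suppose that its increments within distance $D$ of $y$ are those of $p_w$, and let $p'$ be obtained by inserting the increments of $p_\cell$ at $y$. Then
\begin{equation}\label{locality}
\mQ(p')-\mQ(p)=\Delta_y(w)+O(kM^2/D).
\end{equation}
Indeed, two kinds of pairs are not accounted for in $\Delta_y$. Pairs of old points on opposite sides of $y$, at distance $d\ge D$, number $O(d)$ for each $d$, and each changes by $O(kM^2d^{-3})$. Pairs of a new point and an old point at distance at least $D$ contribute $O(kM^2/D)$ in total.

\subsection{The change of energy}

\begin{lem}\label{change}
Let $I=[a,a+R)$ with $|a-Nx_r|\le3R$. Let $\lambda$ be any partition with $|G|\le2M$ and $G(u)=0$ for $|u|\ge5N/2$, and let $w$ be its word in $I$. Let $\lambda'$ be the partition obtained by inserting $\cell$ after the $y$-th letter of $w$, where $D\le y\le R-D$. Then
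\begin{align}
\mH(\lambda')-\mH(\lambda)&=C_N+\langle\gamma_r,G_\lambda\rangle+\tfrac12\Delta_y(w)+O(N^{-c}),\label{dH}\\
\langle f,G_{\lambda'}\rangle&=\langle f,G_\lambda\rangle+\langle f,\tau_r\circ\sigma\rangle+O(N^{-c})\label{dG}
\end{align}
for admissible $f$. Here $C_N$ depends only on $N$, $r$ and $a$.
\end{lem}

\begin{proof}
On $I$ we have $s_u=r+O(R/N)$. Define $s^\flat$ by putting $s^\flat=r$ on $I$ and adjusting $s_{a-1}$ so that $\sum(s^\flat-s)=0$. Then $\|s^\flat-s\|_{\ell^1}=O(R^2/N)$. The deviation $G^\flat(u)=\sum_{v\ge u}(\eta_v-s^\flat_v)$ has the increments of $p_w$ on $I$. It differs from $G$ only on $[a,a+R]$, by $O(R^2/N)$.

Let $\eta'$ be $\eta$ with $\cell$ inserted, the left part being kept in place. Let $s'$ be $s^\flat$ with $k$ further entries $r$ inserted in $I$. This sequence does not depend on $y$. The deviation $G'$ of $\eta'$ from $s'$ is $G^\flat$ with the increments of $p_\cell$ inserted. By \eqref{exp2} and \eqref{locality},
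$$
\mH(\eta')-\mH(\eta)=\mH(s')-\mH(s^\flat)+\sum_uF_{s'}(u)G'(u)-\sum_uF_{s^\flat}(u)G^\flat(u)+\tfrac12\Delta_y(w)+O(N^{-c}).
$$
We take $C_N=\mH(s')-\mH(s^\flat)$. On $I$ and on its lengthened version, both $F_{s^\flat}$ and $F_{s'}$ are $O(R^2N^{-1}\log N)$ by \eqref{exp2} and \eqref{Fs}. These sites therefore contribute $O(N^{-c})$.

The numbers $\nu_v=s^\flat_{v-1}-s^\flat_v$ vanish for $a<v<a+R$, and the insertion moves those with $v\ge a+R$ by $k$. Hence
\begin{align*}
F_{s'}(u)-F_{s^\flat}(u)&=\sum_{v\ge a+R}\nu_v\log\Bigl(1+\frac k{v-u}\Bigr)&&(u\le a),\\
F_{s'}(u+k)-F_{s^\flat}(u)&=\sum_{v\le a}\nu_v\log\Bigl(1+\frac k{u-v}\Bigr)&&(u\ge a+R).
\end{align*}
These are Riemann sums for $N^{-1}\gamma_r(u/N)$. If $d=|u-Nx_r|\ge10R$ and $|u|\leq 3N$, they differ from $\int_{u/N}^{(u+1)/N}\gamma_r\,\d x$ by $O(k^2R^2/(Nd))$. The sites with $d<10R$ contribute $O(N^{-c})$, both to the sums above and to $\langle\gamma_r,G\rangle$. Since $|G|\le2M$, this proves \eqref{dH}.

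The sequence of $\lambda'$ is $(\eta'_{u+l})_u$. So $h_{\lambda'}(u)=h_\lambda(u+l)+l$ to the left of the insertion, and $h_{\lambda'}(u)=h_\lambda(u-k+l)$ to its right. As $\sigma$ is H\"older continuous of order $1/2$, we get
$$
G_{\lambda'}(u)=\begin{cases}G_\lambda(u+l)+l\,(1-\sigma(u/N))+O(k^2N^{-1/2}),&\text{on the left},\\
G_\lambda(u-k+l)+(k-l)\,\sigma(u/N)+O(k^2N^{-1/2}),&\text{on the right}.\end{cases}
$$
The middle terms equal $\tau_r(\sigma(u/N))$ except at $O(R)$ sites. The admissibility of $f$ now gives \eqref{dG}.
\end{proof}

The last computation also shows that $\sup|G_{\lambda'}|$ and $\sup|G_\lambda|$ differ by $O(k)$.

\subsection{Averaging over the place of insertion}

If $w'$ is obtained from $w\in\{0,1\}^L$ by inserting $\cell$ after the $y$-th letter, where $D\le y\le L-D$, put
$$
a^+_y(w)=\min\{1,e^{-\beta\Delta_y(w)/2}\},\qquad a^-_y(w')=\min\{1,e^{\beta\Delta_y(w)/2}\}.
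$$
Put $a^-_y(w')=0$ if $w'$ does not arise in this way. Then
\begin{equation}\label{balance}
a^+_y(w)=e^{-\beta\Delta_y(w)/2}\,a^-_y(w').
\end{equation}
Let $A^\pm(w)=\sum_ya^\pm_y(w)$. Each term is at most $1$ and depends on $O(D)$ consecutive letters. So one insertion or removal changes $A^\pm$ by $O(D)$.

\begin{lem}\label{widom}
There is a number $z=z(N,r,\beta)>0$ with the following property. Let $I$ be an interval of length $L\in[R,2R]$ within distance $4R$ of $Nx_r$, with $I\subset[1,\infty)$ if $\iota=2$. It is overwhelmingly likely that the word $w$ of $\lambda$ in $I$ satisfies
\begin{equation}\label{good}
A^\pm(w)\ge RN^{-1/100},\qquad A^+(w)/A^-(w)=z\bigl(1+O(N^{-1/50})\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $Z(L,j;M')$ be the sum of $e^{-\beta\mQ(w)/2}$ over the words of length $L$ with $j$ ones and $\osc w\le M'$. We define $z$ by
$$
z^T=Z(kT,lT;4M).
$$
There are at most $2^{kT}$ words in this sum, and one of them is $\cell^T$. Hence $e^{-Ck^3}\le z\le2^k$, and so $z^{\pm1}\le N^{o(1)}$. Fix $j$. Write $Z_\pm=Z(L\pm kT,j\pm lT;4M)$, $Z_0=Z(L,j;8M)$ and $K=CM^2\log N$.

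{\it Step 1.} We claim that
\begin{equation}\label{paste}
Z_+\le e^Kz^TZ_0,\qquad Z_-\le e^Kz^{-T}Z_0 .
\end{equation}
The second inequality follows from the cutting bound, by concatenating a word counted by $Z_-$ with a word counted by $z^T$.

For the first, take a word $w$ counted by $Z_+$. The integer $p_w(i+kT)-p_w(i)$ changes by at most $1$ when $i$ increases by $1$. If it never vanished, it would have constant sign, and then $\osc w\ge\lfloor L/kT\rfloor>4M$. So $w$ has a factor of length $kT$ with $lT$ ones. Remove this factor and record its position, for which there are at most $L+1$ choices. The cutting bound gives the claim.

{\it Step 2.} Let $U=C_2DT$ with $C_2$ large. We claim that, for both signs,
\begin{equation}\label{chain}
\sum_we^{-\beta\mQ(w)/2}\Bigl(\frac{(A^\pm(w)-U)_+}{A^\mp(w)+U}\Bigr)^T\le e^KZ_\pm,
\end{equation}
where $w$ runs over the words of length $L$ with $j$ ones and $\osc w\le3M$.

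For the upper sign, consider chains $w=w^0,w^1,\dots,w^T$ of insertions at places $y_1,\dots,y_T$, none of them strictly inside a previously inserted cell. All words in such a chain have oscillation at most $3M+2k\le4M$. At each step at most $kT$ places are forbidden, and $A^\pm(w^i)=A^\pm(w)+O(DT)$. So the left side of \eqref{chain} is at most
$$
\sum_{\text{chains}}e^{-\beta\mQ(w^0)/2}\prod_{i=1}^T\frac{a^+_{y_i}(w^{i-1})}{A^-(w^i)}
\le e^{O(kTM^2/D)}\sum_{\text{chains}}e^{-\beta\mQ(w^T)/2}\prod_{i=1}^T\frac{a^-_{y_i}(w^i)}{A^-(w^i)},
$$
where we used \eqref{locality} and \eqref{balance}. For fixed $w^T$, summing successively over $y_1,\dots,y_T$ gives at most $1$. This proves the claim, since $kTM^2/D\le K$. For the lower sign we use chains of removals, which do not increase the oscillation.

{\it Step 3.} Put $\varepsilon=N^{-1/50}$. By \eqref{paste} and \eqref{chain}, the words in \eqref{chain} that violate one of the inequalities
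\begin{equation}\label{twosided}
A^+-U\le(1+\varepsilon)z\,(A^-+U),\qquad A^--U\le(1+\varepsilon)z^{-1}(A^++U)
\end{equation}
have total weight at most $2e^{2K}(1+\varepsilon)^{-T}Z_0\le e^{-N^{1/40}}Z_0$.

On $I$, the function $G-p_w$ is constant up to $O(R^2/N)$. Hence $\mQ_I(G)=\mQ(w)+o(1)$ whenever $|G|\le10M$, and the word of a rigid $\lambda$ has $\osc w\le3M$. Condition on the letters outside $I$ (outside $I\cup-I$ if $\iota=2$) and on the number $j$ of ones in $I$. Lemma \ref{local}(a) and Proposition \ref{rigidity} then show that \eqref{twosided} is overwhelmingly likely.

Since $J$ is decreasing, an insertion does not increase the energy of any pair of old points. Therefore $\Delta_y(w)\le Ck^3+Ck\,\mE(y')$, where $y'$ is the point of $\bZ$ corresponding to $y$. By Lemma \ref{local}(b), it is overwhelmingly likely that $A^+\ge Re^{-Ck^3}=RN^{-o(1)}$. As $U=O(RN^{-1/10})$, the first inequality in \eqref{twosided} gives $A^-\ge RN^{-o(1)}$. The two inequalities together give \eqref{good}.
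\end{proof}

\begin{proof}[Proof of Theorem \ref{insertion}]
Let $I=[a,a+R)$ with $a=\lfloor Nx_r\rfloor+R$. An {\it edge} is a triple $(\lambda,y,\lambda')$, where $\lambda\in\mS$, $D\le y\le R-D$, and $\lambda'$ is obtained by inserting $\cell$ after the $y$-th letter of the word $w$ of $\lambda$ in $I$. If $\iota=2$, we also insert the mirror word $1^{k-l}0^l$, which is the cell of $1-r$, at the mirror place. Then $\lambda'\in\mS$, and the lengthened word $w'$ occupies a fixed interval $I'$ of $R+k$ sites. Conversely, every $\lambda'\in\mS$ and every $y$ with $a_y^-(w')>0$ belong to exactly one edge.

Let $\mG$ (respectively $\mG'$) be the set of rigid elements of $\mS$ whose word in $I$ (respectively $I'$) satisfies \eqref{good}. Call an edge {\it good} if $\lambda\in\mG$ or $\lambda'\in\mG'$. On a good edge, $A^+(w)=zA^-(w')(1+O(N^{-c}))$ and Lemma \ref{change} applies. If $\iota=2$ we apply it twice; the two insertions have the same local cost, and $2b=\beta$. In both cases
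$$
\frac{\PP^*(\lambda')}{\PP^*(\lambda)}=\exp\Bigl(\text{const}-\langle f_{\hat\tau_r},G_\lambda\rangle-\frac\beta2\Delta_y(w)+O(N^{-c})\Bigr).
$$
By \eqref{balance} and \eqref{dG}, there is a number $K_r>0$, independent of $f$, such that
$$
\PP^*(\lambda)\,e^{X_N(f-f_{\hat\tau_r})(\lambda)}\frac{a_y^+(w)}{A^+(w)}
=K_r\,e^{-\langle f,\hat\tau_r\circ\sigma\rangle}\,\PP^*(\lambda')\,e^{X_N(f)(\lambda')}\frac{a_y^-(w')}{A^-(w')}\bigl(1+O(N^{-c})\bigr)
$$
on every good edge.

Sum this over the good edges. The fractions on the left add up to $1$ for $\lambda\in\mG$, and to at most $1$ for the other $\lambda$. The same holds on the right with $\mG'$. By Proposition \ref{moments}, the exponentials have $L^2(\PP^*)$-norm $N^{o(1)}$. So by the Cauchy--Schwarz inequality, the complements of $\mG$ and $\mG'$ contribute $O(N^{-A})$ for every $A$. Taking $f=0$ shows that $K_r^{\pm1}\le N^{o(1)}$. For general $f$ we obtain
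$$
\Phi_N(f-f_{\hat\tau_r})=K_r\,e^{-\langle f,\hat\tau_r\circ\sigma\rangle}\Phi_N(f)+O(N^{-c}).
$$
Use this relation, in either direction, a bounded number of times. It gives \eqref{period} with some factor independent of $f$ in place of $\Phi_N(f_\Gamma)$. Putting $f=0$ identifies this factor up to $O(N^{-c})$.
\end{proof}

\section{The proof of Theorem \ref{poisson}}

Let $\mV$ be the real span of the generators $\hat\tau_r$. For $\iota=2$ it consists of the functions in the span of the $\tau_r$ that satisfy $\Gamma(1-t)=\Gamma(t)$. Write $\Gamma(\phi/\pi)=\sum_ja_j\sin j\phi$, and put
$$
B(\Gamma,\Gamma')=\frac{b\pi^2}2\sum_{j\ge1}j\,a_ja'_j,\qquad B(\Gamma)=B(\Gamma,\Gamma).
$$

\begin{lem}\label{form}
For $\Gamma,\Gamma'\in\mV$ we have $\langle f_\Gamma,\Gamma'\circ\sigma\rangle=B(\Gamma,\Gamma')$ and $\operatorname{Var}\fG(f_\Gamma)=B(\Gamma)$. The functions $f_\Gamma$ are dense in $L^2(-2,2)$ if $\iota=1$, and in its even part if $\iota=2$.
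\end{lem}

\begin{proof}
Let $\phi_0=\pi r$. In the variable $\phi$ the measure $\vartheta$ is $\d\phi/\pi$, and an elementary integration gives
\begin{equation}\label{gamma}
\frac{\gamma_r(2\cos\phi)}k=\frac1{2\pi\sin\phi}\log\left|\frac{\sin\frac{\phi+\phi_0}2}{\sin\frac{\phi-\phi_0}2}\right|
=\frac1\pi\sum_{j\ge1}\frac{\sin j\phi_0}j\,\frac{\sin j\phi}{\sin\phi}.
\end{equation}
The coefficients of $\tau_r$ are $a_j=2k\sin(j\phi_0)/(\pi j)^2$. Therefore
$$
2\sin\phi\,f_\Gamma(2\cos\phi)=b\pi\sum_jja_j\sin j\phi ,
$$
and the two formulas follow from Parseval's identity.

Let $p\in L^2(-2,2)$ be orthogonal to every $\gamma_r$. By continuity it is orthogonal to the kernel \eqref{gamma} for every $\phi_0\in(0,\pi)$. Multiply by $\sin j\phi_0$ and integrate over $\phi_0$. Fubini's theorem applies, because the kernel is nonnegative, its integral against $\sin\phi_0$ is $1/2$, and $|\sin j\phi_0|\le j\sin\phi_0$. We find that $p$ is orthogonal to $U_{j-1}(x/2)$ for every $j$, so $p=0$. The case $\iota=2$ follows because $\gamma_{1-r}(x)=\gamma_r(-x)$.
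\end{proof}

A tent function of height $1$, whose two sides lie over intervals of lengths $\alpha\le\alpha'$, has coefficients $|a_j|\le C\min\{\alpha',j^{-1},(\alpha j^2)^{-1}\}$. Hence
\begin{equation}\label{tent}
B(\text{tent})\le C\bigl(1+\log(\alpha'/\alpha)\bigr).
\end{equation}
By the same bound on the coefficients, the average of $i_0$ concentric symmetric tents with $\alpha=\alpha_02^{-i}$, $1\le i\le i_0$, has $B=O(1/i_0)$. Consequently, {\it the values of an element of $\mV$ at finitely many rational points are also taken by elements of $\mV$ with arbitrarily small $B$.}

The next proposition contains the passage from periodicity to the Gaussian law.

\begin{prop}\label{farey}
Let $X$ be a centered linear process on $\{f_\Gamma\mid\Gamma\in\mV\}$ with finite exponential moments $\Phi(f)=\bE e^{X(f)}$. Suppose that
$$
\Phi(f_{\Gamma+\hat\tau_r})=\Phi(f_\Gamma)\,\Phi(f_{\hat\tau_r})\,e^{B(\Gamma,\hat\tau_r)}
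$$
for every $\Gamma\in\mV$ and every generator $\hat\tau_r$. Then $X(f_\Gamma)$ is Gaussian with variance $B(\Gamma)$.
\end{prop}

\begin{proof}
Put $\Theta(\Gamma)=\Phi(f_\Gamma)\exp(-B(\Gamma)/2-\ell(\Gamma))$, where the real linear functional $\ell$ is chosen so that $\Theta(\hat\tau_r)=1$ for all generators. By hypothesis, $\Theta$ is periodic under the lattice spanned by the generators. It suffices to prove that $\Theta=1$, since the centering of $X$ then gives $\ell=0$.

For $\Gamma,\Lambda\in\mV$ the function $t\mapsto\Theta(\Gamma+t\Lambda)$ is entire, and
\begin{equation}\label{growth}
|\Theta(\Gamma+(t+\ii t')\Lambda)|\le\Theta(\Gamma+t\Lambda)\,e^{t'^2B(\Lambda)/2}\qquad(t,t'\in\bR).
\end{equation}
If $\Lambda$ belongs to the lattice, this function has period $1$. Shifting the contour by $2\pi j/B(\Lambda)$, we see that its $j$-th Fourier coefficient is at most $e^{-2\pi^2j^2/B(\Lambda)}$ times its mean. Hence, for lattice elements with $B(\Lambda)\le1$,
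\begin{equation}\label{flat}
|\log\Theta(\Gamma+t\Lambda)-\log\Theta(\Gamma)|\le Ce^{-2\pi^2/B(\Lambda)}\qquad(\Gamma\in\mV,\ t\in\bR).
\end{equation}

Let $r_1=l_1/k_1<r=l/k<r_2=l_2/k_2$ be consecutive in the Farey sequence of order $k$, so that $k=k_1+k_2$ and $l=l_1+l_2$. With $\tau_0=\tau_1=0$, put
$$
\Lambda_r=\tau_r-\tau_{r_1}-\tau_{r_2}.
$$
This is the tent supported on $[r_1,r_2]$ with peak $1/k$ at $r$. Its sides lie over intervals of lengths $1/(kk_1)$ and $1/(kk_2)$. Put $\hat\Lambda_r=\Lambda_r$ if $\iota=1$, and $\hat\Lambda_r=\Lambda_r+\Lambda_{1-r}$ for $r\le1/2$ if $\iota=2$. The $\hat\Lambda_r$ are related to the generators by a unitriangular integer matrix. So they belong to the lattice and form a basis of $\mV$. By \eqref{tent},
$$
B(\hat\Lambda_r)\le Ck^{-2}\log k .
$$

Let $\mV_K$ be the span of the $\hat\Lambda_r$ with $k>K$. Since $\Lambda_r$ vanishes at all fractions other than $r$ with denominator at most $k$, the space $\mV_K$ consists of the elements of $\mV$ vanishing at all fractions with denominator at most $K$. For large $K$, applying \eqref{flat} to one basis element at a time gives
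\begin{equation}\label{high}
|\log\Theta(\Gamma+\Gamma')-\log\Theta(\Gamma)|\le\varepsilon_K:=C\sum_{k>K}k\,e^{-ck^2/\log k}\qquad(\Gamma\in\mV,\ \Gamma'\in\mV_K).
\end{equation}

Now let $k\le K$ and $\Gamma\in\mV$. The periodic function $\theta(t)=\Theta(\Gamma+t\hat\Lambda_r)$ attains its maximum at some $t_*$. Choose $\Lambda\in\hat\Lambda_r+\mV_K$ with $B(\Lambda)$ arbitrarily small, and put $\tilde\theta(t)=\Theta(\Gamma+t\Lambda)$. By \eqref{high}, $e^{-\varepsilon_K}\theta\le\tilde\theta\le e^{\varepsilon_K}\theta$ on $\bR$. Cauchy's estimate on circles of radius $B(\Lambda)^{-1/2}$, together with \eqref{growth}, gives $|\tilde\theta'|\le CB(\Lambda)^{1/2}\theta(t_*)$ on $\bR$. Apply this on $[t_*,t_*+1]$ and let $B(\Lambda)\to0$. We obtain $\min\theta\ge e^{-2\varepsilon_K}\max\theta$.

There are at most $K^2$ fractions with $k\le K$. Hence $|\log\Theta(\Gamma)|\le(2K^2+1)\varepsilon_K$ for every $\Gamma\in\mV$, and the right side tends to $0$ as $K\to\infty$.
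\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
By Proposition \ref{moments}, every sequence $N\to\infty$ has a subsequence along which the finite-dimensional distributions of $X_N$ converge, together with all exponential moments. The limit $X$ is a centered linear process on $L^2(-4,4)$ with $\bE X(f)^2\le C\|f\|^2$. Theorem \ref{insertion} and Lemma \ref{form} show that it satisfies the hypothesis of Proposition \ref{farey}. So $X(f_\Gamma)$ has the law of $\fG(f_\Gamma)$.

By Proposition \ref{rigidity} and continuity in $L^2$, we have $X(f)=0$ whenever $f$ vanishes on $(-2,2)$. If $\iota=2$, then $G(1-u)-G(u)$ is deterministic, so $X(f)=0$ for odd $f$. By the density statement of Lemma \ref{form}, $X(f)$ has the law of $\fG(f)$ for every $f$. Therefore
\begin{equation}\label{limit}
\lim_{N\to\infty}\Phi_N(f)=\bE e^{\fG(f)}\qquad\text{for every complex }f\in L^2(-4,4).
\end{equation}

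If $f$ is locally Lipschitz and $\lambda$ is rigid, then $Y_N(f)-\langle f,G\rangle$ is deterministic up to $O(M/N)$. By Proposition \ref{rigidity} and \eqref{tail}, the non-rigid $\lambda$ contribute $o(1)$ to every moment.
\end{proof}

\section{Depoissonization}

Fix a real Lipschitz function $f$ on $[-4,4]$. Since $X_N(1)=\iota(S-\bE^*S)/N$, the function
$$
\varphi_N(t)=\Phi_N(f+\ii t/\iota)=\bE^*\bigl[e^{X_N(f)+\ii t(S-\bE^*S)/N}\bigr]
$$
is a weighted characteristic function of $S$. We need an integrable bound for it on $|t|\le\pi N$.

\begin{lem}\label{low}
There is $t_0$ such that $|\varphi_N(t)|\le Ct^{-2}$ for $t_0\le|t|\le(\log N)^{28}$.
\end{lem}

\begin{proof}
Let $r_j=j/(2j+1)$ and $q=112$, and put
$$
\Psi=\sum_{i=0}^q(-1)^i\binom qi\hat\tau_{r_{j+i}} .
$$
The function $2\tau_{r_j}-\tau_{r_{j-1}}-\tau_{r_{j+1}}$ is the tent on $[r_{j-1},r_{j+1}]$ with peak $1/(2j+1)$ at $r_j$, and its two sides are comparable. Hence $\sup|\Psi|=O(1/j)$, and $B:=B(\Psi)=O(j^{-2})$ by \eqref{tent}. With $k=2j+1$ we have
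$$
\iota^{-1}\langle1,\hat\tau_{r_j}\circ\sigma\rangle=\frac{2k}\pi\cos\frac\pi{2k}=\frac{2k}\pi-\frac\pi{4k}+\cdots,
$$
a convergent Laurent series in $k$. Taking the $q$-th difference, we find $|\langle1,\Psi\circ\sigma\rangle|\sim Cj^{-q-1}$ with $C>0$.

For $|t|\ge t_0$ we can therefore choose $j\asymp|t|^{1/(q+1)}$ with $|t\langle1,\Psi\circ\sigma\rangle|/\iota\in[1,2]$. Then $\omega=\exp\langle f+\ii t/\iota,\Psi\circ\sigma\rangle$ is bounded and satisfies $|\omega-1|\ge1/2$. The denominators occurring in $\Psi$ are at most $(\log N)^{1/4}$, because $28/113<1/4$.

Let $\mathcal Z=e^{X_N(f_\Psi)}/\Phi_N(f_\Psi)$. For every fixed integer $m\ge0$, Theorem \ref{insertion} and Lemma \ref{form} give
$$
\bE^*\mathcal Z^m=e^{m(m-1)B/2}+O(N^{-c}),\qquad
\bE^*\bigl[\mathcal Z^me^{X_N(f+\ii t/\iota)}\bigr]=e^{m(m-1)B/2}\omega^m\varphi_N(t)+O(N^{-c}).
$$
Put $p=2(q+1)$. The first formula says that $\mathcal Z$ has the moments of a lognormal variable of mean $1$, up to $O(N^{-c})$. So $\bE^*(\mathcal Z-1)^{2p}=O(B^p+N^{-c})$. The second formula gives
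$$
\bE^*\bigl[(\mathcal Z-1)^pe^{X_N(f+\ii t/\iota)}\bigr]=\bigl((\omega-1)^p+O(B)\bigr)\varphi_N(t)+O(N^{-c}).
$$
If $t_0$ is large, the Cauchy--Schwarz inequality yields $|\varphi_N(t)|\le C(j^{-p}+N^{-c})\le Ct^{-2}$.
\end{proof}

\begin{lem}\label{highfreq}
We have $\varphi_N(t)=O(N^{-2})$ for $(\log N)^{28}\le|t|\le\pi N$.
\end{lem}

\begin{proof}
We construct many weakly interacting switches, each of which changes the phase of $e^{\ii\theta S}$, where $\theta=t/N$. Put $\delta=M^{-3}$, and choose the number $n_0$ of switches and their length $\rho$ as follows:
$$
(n_0,\rho)=\begin{cases}\bigl(\lceil N^{3/5}\rceil,\ 3\bigr),&\text{for}\quad|\theta|\ge N^{-1/4},\\
\bigl(\lceil\log^3N\rceil,\ \lceil1/(\delta|\theta|)\rceil\bigr),&\text{for}\quad|\theta|<N^{-1/4}.\end{cases}
$$
Let $d_0=\lfloor\delta N/2n_0\rfloor$. In both cases $\rho+M^3\le d_0/4$.

{\it The switches.} For $1\le i\le n_0$, take a uniform integer $o_i\in[0,M^3]$ and a fair coin $\epsilon_i\in\{0,1\}$, all independent of each other and of $\lambda$. Put $a_i=\lfloor\delta N\rfloor+id_0+o_i$ and $I_i=[a_i,a_i+\rho)$. These intervals lie in $[\delta N,2\delta N]$.

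Switch $i$ exchanges the state ($\epsilon_i=0$, the word in $I_i$ is $10v$) with the state ($\epsilon_i=1$, the word in $I_i$ is $v10$), for any word $v$. In all other states it is unavailable. If $\iota=2$, it acts on $-I_i$ as well, so as to preserve \eqref{mirror}. The switches are commuting involutions, so they partition the extended probability space into cubes.

Let $\lambda$ be rigid. If $\epsilon_i=0$ and switch $i$ is available, it changes $h(u)$ by
\begin{equation}\label{switch}
D_i(u)=G(u+2)-G(u)+(1-s_u-s_{u+1})\qquad(a_i<u\le a_i+\rho-2),
\end{equation}
and by at most $1$ at $u=a_i+\rho-1$. Here $1-s_u-s_{u+1}$ is monotone and equals $(1+o(1))u/\pi N$. The partial sums of $D_i$ are therefore $O(\rho\delta+M)$, and the same holds for an available switch with $\epsilon_i=1$. The switch changes $S$ by $\alpha_i=\sum_uD_i(u)$. If $\rho=3$ then $\alpha_i=\pm1$. Otherwise \eqref{switch} gives $1/5\le|\theta\alpha_i|\le1$.

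Parametrize the cube containing our state by variables $x_i\in\{0,1\}$, one for each available switch, with our state at $x=0$. By \eqref{exp2}, the weight $\PP^*e^{X_N(f)}$ on the cube is proportional to
$$
\exp\Bigl(\sum_i\mu_ix_i+\sum_{i<j}\mu_{ij}x_ix_j\Bigr).
$$
The number $\mu_{ij}$ is a constant multiple of $\sum_{u,v}J(|u-v|)D_i(u)D_j(v)$, together with the mirror terms if $\iota=2$. Summing by parts in both variables, we get $|\mu_{ij}|\le C(\rho\delta+M)^2/(d_0|i-j|)^2$. In both regimes it follows that $\sum|\mu_{ij}|\le1$.

{\it Effective switches.} Call switch $i$ {\it effective} if it is available, $\epsilon_i=0$, and $\mE(a_i)+\mE(a_i+\rho)\le C_3$. We claim that then $\mu_i=O(1)$.

The linear terms, which come from $F_s$ and from $f$, are $O(\rho N^{-1}\log N)=o(1)$. The last term in \eqref{switch} has total variation $O(\delta)$, so by the cutting bound it changes $\mQ$ by $O(M\delta\log N)=o(1)$. The rest of the change consists in deleting two values of $G$ next to $a_i$, and inserting two values within $O(1)$ of $G(a_i+\rho)$ next to $a_i+\rho$. Consider the pairs involved, as in the proof of \eqref{locality}, and use
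$$
(G(u)-G(v))^2\le2(G(u)-G(y))^2+2(G(v)-G(y))^2
$$
for the pairs straddling $y\in\{a_i,a_i+\rho\}$. This shows that $\mQ$ changes by $O(1+\mE(a_i)+\mE(a_i+\rho))$. For $\iota=2$ the mirror change is estimated in the same way, and its interaction with the change in $I_i$ is $o(1)$. The claim follows.

It is overwhelmingly likely that the bound of Lemma \ref{local}(b) holds on each of the intervals over which $a_i$ and $a_i+\rho$ range. A run of $\ell$ equal letters in such an interval contributes at least $c\ell^2$ to $\sum\mE(y)$. By the Cauchy--Schwarz inequality, the word $10$ begins at a positive fraction of the sites. By Markov's inequality, if $C_3$ is large, each switch is effective with conditional probability at least $c$ given $\lambda$, independently of the others. So it is overwhelmingly likely that $\lambda$ is rigid and at least $cn_0$ switches are effective. By Proposition \ref{moments}, the cubes containing no such state contribute $O(N^{-2})$ to $\varphi_N(t)$.

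{\it The sum over a cube.} On each remaining cube, take such a state as the origin. Expand $\exp(\sum\mu_{ij}x_ix_j)$ in its Taylor series up to order $p=\lceil\log N\rceil$. The remainder is $O(1/p!)$. The absolute values of the coefficients have sum at most $e$, and each monomial involves at most $2p$ variables. Every effective switch not involved in a monomial contributes the factor
$$
\frac{|1+e^{\mu_i+\ii\theta\alpha_i}|}{1+e^{\mu_i}}\le e^{-c(\theta\alpha_i)^2}.
$$
In both regimes $(cn_0-2p)\min_i(\theta\alpha_i)^2\ge c\log^3N$. So the sum of $\PP^*e^{X_N(f)+\ii\theta S}$ over the cube is $O(N^{-2})$ times the sum of $\PP^*e^{X_N(f)}$. Adding over the cubes proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The mean of $S$ under $\PP_N$ increases continuously from $0$ to $\infty$ with $N$. Choose $N=N(n)$ so that it equals $n$. By Proposition \ref{rigidity} and \eqref{tail}, we have $\bE^*S=n+o(1)$ and $\iota n=N^2+O(NM)$. Fourier inversion gives
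$$
N\,\bE^*\bigl[e^{X_N(f)}\mathbf 1_{S=n}\bigr]=\frac1{2\pi}\int_{-\pi N}^{\pi N}\varphi_N(t)\,e^{\ii t(\bE^*S-n)/N}\,\d t .
$$
By \eqref{limit} and Lemmas \ref{low} and \ref{highfreq}, the right side converges to
$$
\frac1{2\pi}\int_\bR\bE\,e^{\fG(f)+\ii t\fG(1)/\iota}\,\d t .
$$
The variable $\fG(1)$ is a nonzero multiple of $\xi_1$. Dividing by the same formula with $f=0$, we obtain
$$
\lim_{n\to\infty}\bE^*\bigl[e^{X_N(f)}\bigm|S=n\bigr]=\bE\bigl[e^{\fG(f)}\bigm|\xi_1=0\bigr]=\bE e^{\fG^0(f)} .
$$
This holds for all real multiples of $f$. So, conditionally on $S=n$, the variable $X_N(f)$ converges to $\fG^0(f)$ with all moments.

The case $f=0$ also shows that $\PP_N(S=n)\ge c/N$. Hence rigidity remains overwhelmingly likely under the conditioned measure. For rigid $\lambda$, since $\sqrt{\iota n}=N+O(M)$, the difference $Y_{\sqrt{\iota n}}(f)-X_N(f)$ is deterministic up to $O(M^2/N)$. For all other $\lambda$ with $S=n$, the variable $Y_{\sqrt{\iota n}}(f)$ is bounded by a power of $n$. This proves the theorem.
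\end{proof}

\begin{remark}
Theorem \ref{main} is centered at the mean. Proposition \ref{rigidity} locates the mean height within $(\log n)^4$ of the limit shape, but we have not identified its term of order one. We expect this term to involve the free energy of the lattice gas at each rational density, through the numbers $z$ of Lemma \ref{widom}. Any effect of crystallization on the macroscopic limit should appear there, since by Theorem \ref{main} it does not appear in the fluctuations.
\qed
\end{remark}

\end{document}
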